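\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\def\g{\mathfrak{g}} \def\s{\mathfrak{s}} \def\m{\mathfrak{m}} \def\z{\mathfrak{c}}
\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cB}{\mathcal{B}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}} \newcommand{\cK}{\mathcal{K}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}} \newcommand{\cR}{\mathcal{R}} \newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut} \DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob} \DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
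\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\begin{document}

\title[Lattices and the Baum--Connes conjecture]{The Baum--Connes conjecture with coefficients ascends from lattices to simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice, uniform or not, in a connected simple Lie group $G$ with finite centre. We prove that $\Gamma$ satisfies the Baum--Connes conjecture with coefficients if and only if $G$ does. The conjecture for a single lattice therefore implies it for every closed subgroup of $G$, and the conjecture for the groups $\SL_n(\Z)$ is equivalent to the conjecture for all almost connected groups. The proof takes tensor powers of an algebra of singular integral operators on $L^2(G/\Gamma)$.
\end{abstract}

\maketitle

\section{Introduction}

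\subsection{Motivation and outline}
In \cite{Clare}, P.~Clare attached Hilbert modules to measured spaces with group actions. For a semisimple Lie group $G$, he proposed to analyse $C^*_r(G)$ through the modules that implement parabolic induction, and this analysis was completed in \cite{CCH}. One of the main reasons for studying $C^*_r(G)$ is to compute its $K$-theory. The answer is the Connes--Kasparov isomorphism \cite{Wassermann,Laf02,CEN}, which is the Baum--Connes conjecture for $G$.

The conjecture \emph{with coefficients} predicts the $K$-theory of all reduced crossed products $A\rtimes_r G$. It passes to closed subgroups \cite{CE}, and the classical way to obtain it for a lattice is to prove it for the ambient group. In real rank one this is achieved by Julg's programme \cite{Julg}, whose last analytic step is due to Gimperlein and Goffeng \cite{GG}. In higher rank the conjecture with coefficients is open, and Lafforgue's strong property (T) \cite{Laf08} obstructs the known methods.

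Some methods apply to lattices rather than to $G$. Lafforgue proved the conjecture with coefficients for hyperbolic groups \cite{Laf12}. Ma, Tiwari and Yu recently proved it without coefficients for uniform lattices of any rank \cite{MTY}. It is thus natural to ask whether a lattice is an easier case than its ambient group, and whether a uniform lattice is easier than $\SL_n(\Z)$. Once coefficients are allowed, the answer to both questions is no.

\begin{theorem}\label{main}
Let $G$ be a connected simple Lie group with finite centre and let $\Gamma$ be a lattice in $G$. Then $\Gamma$ satisfies the Baum--Connes conjecture with coefficients if and only if $G$ does.
\end{theorem}

The new implication is the one from $\Gamma$ to $G$. Earlier results that pass from subgroups to a larger group concern extensions \cite{CE,CEO} or rely on a geometric hypothesis of Haagerup type, as in \cite{DellAiera}. Here there is only the invariant measure on $G/\Gamma$. It splits the inclusion of the constants into the functions on $G/\Gamma$, but by a positive map, which does not act on $K$-theory.

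Section \ref{construction} presents a substitute for this splitting. We remove the constants from $L^2(G/\Gamma)$ and obtain a unital algebra of operators that is equivalent to $\C$ as far as the conjecture is concerned. Its tensor powers then reduce the conjecture to a question about a space of states. In Section \ref{minimal} we study a minimal counterexample $H\subset G$. Section \ref{operators} constructs the operators that control the states, first in the cusps and then at high frequency. Theorem \ref{main} is proved in Section \ref{ascent}, and its consequences are drawn in Section \ref{consequences}.

\subsection{General notations and preliminaries}\label{prelim}
Groups and spaces are locally compact and second countable. A \emph{$Q$-algebra} is a $C^*$-algebra, not necessarily separable, with a continuous action of the group $Q$. It is an algebra \emph{over} the $Q$-space $Y$ if it has an equivariant $C_0(Y)$-algebra structure. Tensor products are maximal, and $\cK$ denotes compact operators. In a unitary representation of $Q$, an operator is \emph{$Q$-continuous} if its orbit map under conjugation is norm continuous.

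We say that $Q$ \emph{satisfies BCC} if the reduced assembly map is bijective for every separable $Q$-algebra. We use the following facts.

\begin{enumerate}[(P1)]
\item Amenable groups satisfy BCC \cite{HK}, and BCC passes to closed subgroups \cite{CE}.
\item If $R$ is a closed amenable normal subgroup of $Q$ and $Q/R$ satisfies BCC, then so does $Q$ \cite{CEO}.
\end{enumerate}

Let $Q$ be a closed subgroup of an almost connected Lie group. Then $Q$ is exact \cite{KW}. Let $\mathsf{C}$ be a mapping cone of Kasparov's Dirac element of the ambient group. It can be chosen separable and nuclear. Put
\[\cO_Q(A)=K_*\big((A\otimes\mathsf{C})\rtimes_r Q\big).\]
The functor $\cO_Q$ has six-term exact sequences, commutes with inductive limits, is Morita invariant, and is additive on orthogonal sums of morphisms. Moreover:

\begin{enumerate}[(P1)]\setcounter{enumi}{2}
\item $Q$ satisfies BCC if and only if $\cO_Q=0$ \cite{MN}. The functor $\cO_Q$ vanishes on algebras over proper $Q$-spaces \cite{CEM}.
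\item If $Q'\subset Q$ is closed, every $Q$-algebra over $Q/Q'$ is induced from $Q'$ \cite{Echterhoff}. By Green's imprimitivity theorem, $\cO_Q(\Ind_{Q'}^QA)\simeq\cO_{Q'}(A)$.
\item If $Q$ is almost connected and satisfies BCC, so does its quotient by a compact normal subgroup $R$.
\end{enumerate}

For (P5), note that $Q$ and $Q/R$ have the same Dirac element, and that $B\rtimes_r(Q/R)$ is a direct summand of $B\rtimes_rQ$ for every $Q/R$-algebra $B$.

\section{General construction}\label{construction}

In this section $H$ is an almost connected Lie group and $\cO=\cO_H$.

\subsection{Negligible spaces}

\begin{definition}
An $H$-algebra $B$ is \emph{acyclic} if $\cO(A\otimes B)=0$ for every $H$-algebra $A$. A morphism is an \emph{equivalence} if $\cO(A\otimes\cdot)$ makes it bijective for every $A$. An $H$-space is \emph{negligible} if all $H$-algebras over it are acyclic.
\end{definition}

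\begin{lemma}\label{negl}
An $H$-space $Y$ is negligible in each of the following cases.
\begin{enumerate}[(a)]
\item $Y$ maps continuously and equivariantly to a negligible space.
\item $Y$ has a negligible invariant open subset with negligible complement, or $Y$ is a union of negligible invariant open subsets.
\item $Y$ is proper, or $Y=H/Q$ where $Q$ satisfies BCC.
\item There is an invariant continuous map $Y\to\R^d$ with negligible fibres.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (a) is clear, (b) follows from exactness and continuity of $\cO$, and (c) from (P3) and (P4).

For (d) we use a bisection argument, as in \cite{CEN}. By induction we may take $d=1$, and we identify $\R$ with $(0,1)$. Let $B$ be an algebra over $Y$, and let $B_I$ be its restriction over a closed interval $I\subset[0,1]$. If $I$ is cut into halves $I'$ and $I''$, the Mayer--Vietoris sequence gives $\cO(B_I)\simeq\cO(B_{I'})\oplus\cO(B_{I''})$. A non-zero class of $\cO(B)$ would thus survive on nested intervals shrinking to a point. By continuity it would survive on a fibre, which is impossible.
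\end{proof}

For a symmetric compact set $\Omega\subset H$ containing $1$, a family $(h_i)$ is \emph{$\Omega$-separated} if $h_i^{-1}h_j\notin\Omega$ whenever $i\neq j$.

\begin{lemma}\label{cluster}
Let $\beta\geq0$ be a continuous function on an $H$-space $Y$. Assume that there is a constant $C$ with the following property: for each $k$ there is $\Omega$ such that
\[\sum_{i=1}^k\beta(h_i^{-1}y)\leq C\]
for all $y\in Y$ and all $\Omega$-separated $h_1,\dots,h_k$. Then the open set $H\cdot\{\beta>0\}$ is negligible.
\end{lemma}

\begin{proof}
It suffices to treat $H\cdot\{\beta>\varepsilon\}$ for $\varepsilon>0$. Choose $k>C/\varepsilon$ and the corresponding $\Omega$. Let $E(y)=\{h:\beta(h^{-1}y)>\varepsilon\}$, and let $n(y)<k$ be the largest size of an $\Omega$-separated family in $E(y)$. The function $n$ is invariant and lower semicontinuous. By Lemma \ref{negl} it is enough to show that $H$ acts properly on each level set $\{n=j\}$ with $j\geq1$.

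Let $y$ lie in this set and let $h_1,\dots,h_j\in E(y)$ be separated. For $y'$ near $y$ in the same level set, these elements belong to $E(y')$, so maximality gives $E(y')\subset\bigcup h_i\Omega$. Hence, as $y$ ranges over a compact set, the non-empty sets $E(y)$ stay in a compact subset of $H$. Properness follows from $E(hy)=hE(y)$.
\end{proof}

\subsection{Removing an invariant vector}

\begin{proposition}\label{corner}
Consider a unitary representation of $H$ with an invariant rank one projection $p\neq1$, and put $q=1-p$. Let $\cA\subset\cB$ be invariant $C^*$-algebras of $H$-continuous operators, with $1\in\cA$ and $\cK\subset\cB$. If $\cA$ and $\cB/\cK$ are acyclic, then the unit map $\C\to q\cB q$ is an equivalence.
\end{proposition}

\begin{proof}
Regard invariant projections as morphisms defined on $\C$. The inclusion $\cK\to\cB$ is an equivalence, so by Morita invariance $p:\C\to\cB$ is one too. The morphism $1=p+q$ factors through $\cA$ and therefore induces zero. Thus $q_*=-p_*$, and $q:\C\to\cB$ is an equivalence.

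The inclusion $q\cB q\to\cB$ restricts to the equivalence $q\cK q\to\cK$ and induces an isomorphism of the quotients. It is therefore an equivalence, and the result follows.
\end{proof}

\subsection{Tensor powers}
The next proof uses the mean-field limit of quantum statistical mechanics \cite{RW}: averages over many tensor factors almost commute.

\begin{proposition}\label{mean}
Let $\cD$ be a unital $H$-algebra such that $\C\to\cD$ is an equivalence, and let $\cS$ be a separable unital $H$-algebra. Let $\Phi_n:\cS\to\cD$ be unital positive maps such that, for each $s\in\cS$,
\[\|h\cdot\Phi_n(s)-\Phi_n(h\cdot s)\|\longrightarrow0\]
uniformly for $h$ in compact sets. Let $Y$ be the space of states of $\cS$ that vanish on every $s$ with $\Phi_n(s)\to0$. If $Y$ is negligible, then $H$ satisfies BCC.
\end{proposition}

\begin{proof}
For $s\in\cS$ put
\[\bar s_n=\frac1n\sum_{i=1}^n1^{\otimes(i-1)}\otimes\Phi_n(s)\otimes1^{\otimes(n-i)}\in\cD^{\otimes n}.\]
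Let $\cR\subset\prod_n\cD^{\otimes n}$ be generated by these sequences and by $\cR_0=\bigoplus_n\cD^{\otimes n}$. The hypothesis on $\Phi_n$ makes $\cR$ an $H$-algebra. Since $\|[\bar s_n,\bar s'_n]\|=O(1/n)$, the quotient $\cR/\cR_0$ is commutative. Composition with $s\mapsto(\bar s_n)$ maps its spectrum continuously and equivariantly to $Y$. So $\cR/\cR_0$ is acyclic, and for every $A$,
\[\cO(A\otimes\cR)\simeq\cO(A\otimes\cR_0)=\bigoplus_n\cO(A\otimes\cD^{\otimes n}).\]
Apply this to the image of a class $c\in\cO(A)$ under the unit of $\cR$. The image of $c$ in $\cO(A\otimes\cD^{\otimes n})$ then vanishes for large $n$. But $\C\to\cD^{\otimes n}$ is a composition of equivalences, so $c=0$.
\end{proof}

\section{Minimal counterexamples}\label{minimal}

\subsection{Setting and notations}
From now on $G$ is as in Theorem \ref{main}. Call a subgroup \emph{standard} if it has the form $SK$, where $S$ is connected semisimple without compact factors and $K$ is a compact group normalising $S$. Such an $S$ is closed and has finite centre, because $G$ is a finite cover of a linear group.

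In Sections \ref{minimal} to \ref{ascent} we assume that $G$ does \emph{not} satisfy BCC. We fix a standard subgroup $H=SK$ that fails BCC and has $\dim S$ minimal. By (P1), $S\neq\{1\}$.

\begin{lemma}\label{subgroups}
Let $Q\subset H$ be a closed subgroup with finitely many components. Then $Q$ satisfies BCC unless it contains $S$ and permutes the simple factors of $S$ transitively.
\end{lemma}

\begin{proof}
Let $K'$ be a maximal compact subgroup of $Q$. It normalises a Levi subalgebra of the Lie algebra of $Q$ \cite{Mostow}. Let $\s'$ be the sum of the non-compact simple ideals of that subalgebra, and let $S'$ be the corresponding connected subgroup. Then $S'\subset S$, since $H/S$ is compact.

Identify $\s'$ with the quotient of the Lie algebra of $Q$ by its largest amenable ideal. This gives a morphism $Q\to\Aut(\s')$ with amenable kernel and open image. Its restriction to $S'K'$ has the same image and compact kernel. If $S'\neq S$, then $S'K'$ satisfies BCC by minimality, and so does $Q$ by (P5) and (P2).

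Suppose now that $S'=S$ and that $Q$ preserves a decomposition $\s=\s_1\oplus\s_2$ into non-zero ideals. The groups $S_iK'$ satisfy BCC, hence so do their images $Q_i$ in $\Aut(\s_i)$. The product $Q_1\times Q_2$ satisfies BCC by the extension theorem of \cite{CEO}, because the product of $Q_1$ with any compact subgroup of $Q_2$ does by (P2). Finally, $Q$ maps onto a closed subgroup of $Q_1\times Q_2$ with compact kernel, so (P1) and (P2) apply.
\end{proof}

\subsection{Measures on projective spaces}
Let $V$ be a finite-dimensional real representation of $H$, and let $\mathbf{H}$ be the Zariski closure of the image of $H$. Since $S$ is semisimple and $K$ is compact, this image is open and of finite index in $\mathbf{H}(\R)$. If $\mathbf{H}$ acts on a real algebraic variety $\mathbf{Y}$, the stabilisers in $H$ of real points have finitely many components.

\begin{lemma}\label{algebraic}
Let $c:Y\to\mathbf{Y}(\R)$ be continuous and $H$-equivariant. If the stabiliser of each $c(y)$ satisfies BCC, then $Y$ is negligible.
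\end{lemma}

\begin{proof}
By Rosenlicht's theorem \cite{Rosenlicht} and noetherian induction, $\mathbf{Y}$ has a finite invariant stratification such that, on each stratum, finitely many invariant regular functions defined over $\R$ separate the $\mathbf{H}$-orbits. By Lemma \ref{negl}(b) and (d), we may assume that $c$ takes values in a single $\mathbf{H}$-orbit. The real points of that orbit form finitely many $H$-orbits, each of them open. Lemma \ref{negl}(a) and (c) conclude the proof.
\end{proof}

\begin{proposition}\label{prob}
If $V^S=0$, the space $\Prob(\PP V)$ of probability measures on $\PP V$ is negligible.
\end{proposition}

\begin{proof}
For a subspace $W$, write $\nu(W)$ for $\nu(\PP W)$. This is upper semicontinuous in the pair $(\nu,W)$. We first cut $\Prob(\PP V)$ into pieces that map to algebraic varieties.

Put $\varepsilon_{\dim V}=1$ and $\varepsilon_{k-1}=\varepsilon_k^2/9$. Let $k(\nu)$ be the least $k\geq1$ such that some $k$-dimensional subspace has mass at least $\varepsilon_k$. Call such subspaces \emph{heavy}. The function $k(\nu)$ is lower semicontinuous, so we may restrict to one of its level sets. Subspaces of dimension less than $k$ then have mass less than $\varepsilon_{k-1}$. If there were $n=\lceil2/\varepsilon_k\rceil$ heavy subspaces, their union would have mass at least $n\varepsilon_k-n^2\varepsilon_{k-1}/2>1$. So their number is bounded.

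Define the \emph{height} of a heavy subspace $W$ as $\lfloor2\nu(W)/\varepsilon_k\rfloor$. The largest height is upper semicontinuous in $\nu$, and we restrict again to a level set. Let $c(\nu)$ be the set of heavy subspaces of largest height. If $\nu_n\to\nu$, any limit of elements of $c(\nu_n)$ belongs to $c(\nu)$. Two distinct elements of $c(\nu_n)$ cannot have the same limit, since that limit would have a larger height. Thus the cardinality of $c(\nu)$ is upper semicontinuous. On each of its level sets $Y$, the map $c$ is a continuous equivariant map to a symmetric power of a Grassmannian. It remains to show that $Y$ is negligible.

Let $Y'\subset Y$ consist of those $\nu$ such that $S$ preserves each $W\in c(\nu)$ and each simple factor of $S$ acts non-trivially on some $W\in c(\nu)$. This set is invariant. It is closed, because the isomorphism class of an $S$-submodule of $V$ is locally constant.

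Let $\nu\notin Y'$ and suppose that the stabiliser of $c(\nu)$ contains $S$. Then $S$ preserves each $W\in c(\nu)$. As $V^S=0$, some but not all simple factors act trivially on the sum of these subspaces, so the stabiliser is not transitive on the factors. By Lemmas \ref{subgroups} and \ref{algebraic}, $Y\setminus Y'$ is negligible.

Finally $S$, hence $H$, acts properly on $Y'$, by Furstenberg's argument \cite{Furstenberg}. Suppose that $\nu_n\to\nu$ and $s_n\nu_n\to\nu'$ in $Y'$, with $s_n\to\infty$ in $S$. Passing to a subsequence and using the Cartan decomposition, choose $W_n\in c(\nu_n)$ with $\|s_n|_{W_n}\|\to\infty$. We may assume that $W_n\to W$ and that $s_n|_{W_n}/\|s_n|_{W_n}\|$ converges to a non-zero endomorphism $L$ of $W$. It is singular, because $\det(s_n|_{W_n})=1$. We may also assume that the restrictions of $\nu_n$ to $\PP W_n$ converge. Their limit is dominated by $\nu$ and has mass at least $\varepsilon_k$. Since $\nu(\ker L)<\varepsilon_{k-1}$, we obtain
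\[\nu'(LW)\geq\varepsilon_k-\varepsilon_{k-1}\geq\varepsilon_{k-1}.\]
This contradicts $\dim LW<k$.
\end{proof}

\section{Operators on $L^2(G/\Gamma)$}\label{operators}

\begin{notation}
Let $X=G/\Gamma$, with its invariant probability measure, and let $\pi$ be the representation of $G$ on $L^2(X)$. We write $\cI$ for the norm closure of $\pi(L^1(G))$. Fix a Euclidean norm on $\g$ and put $\ell(g)=\log\max(\|\Ad g\|,\|\Ad g^{-1}\|)$.
\end{notation}

For $a\in C_c(X)$ and $f\in C_c(G)$, the operator $a\pi(f)$ has a continuous kernel with compact support. Hence $C_0(X)\cdot\cI\subset\cK$.

\subsection{The cusps}
Let $V=\Lambda\g/(\Lambda\g)^S$, so that $V^S=0$. A subspace $W\subset\g$ that is not $S$-invariant defines, through its Pl\"ucker vector, a point $[W]\in\PP V$.

\begin{proposition}\label{cusp}
There exist a continuous proper function $r:X\to[0,\infty)$ with $|r(gx)-r(x)|\leq\ell(g)$, a unital positive map $\mu:C(\PP V)\to L^\infty(X)$ and a constant $C$ such that
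\begin{equation}\label{almost}
\big|\mu(h\cdot f)(hx)-\mu(f)(x)\big|\leq\frac{C\ell(h)\|f\|+\|h\cdot f-f\|}{1+r(x)}
\end{equation}
for all $h\in H$, all $f\in C(\PP V)$ and almost all $x$. In particular, $\mu(f)$ is $H$-continuous.
\end{proposition}

\begin{proof}
Let $\Gamma_x$ be the stabiliser of $x$. For a small $\varepsilon>0$ and for $t\geq0$, put
\[W_t(x)=\mathrm{span}\{u\in\g:\ |u|<\varepsilon e^{-t},\ \exp u\in\Gamma_x\}.\]
By the Zassenhaus--Kazhdan--Margulis theorem \cite[Theorem 8.16]{Raghunathan}, these elements $\exp u$ lie in a connected nilpotent subgroup. Its Lie algebra is stable under $\ad u=\log\Ad(\exp u)$, so it is normalised by $W_t(x)$. Since $\g$ is simple, $W_t(x)\neq\g$.

Let $r(x)$ be the supremum of $0$ and of those $t$ with $W_t(x)\neq0$. It is finite and satisfies $|r(gx)-r(x)|\leq\ell(g)$. It is proper by \cite[Theorem 1.12]{Raghunathan}. For $t\geq\ell(g)$ we have
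\[\Ad(g)W_{t+\ell(g)}(x)\subset W_t(gx)\subset\Ad(g)W_{t-\ell(g)}(x).\]
The family $W_t(x)$ jumps at most $\dim\g$ times. Therefore $W_t(gx)=\Ad(g)W_t(x)$ for all $t$ outside a set of measure at most $(2\dim\g+1)\ell(g)$.

The subspaces $\Ad(g)^{-1}W_t(g\Gamma)$ are spanned by principal logarithms of elements of $\Gamma$, so there are countably many of them. If $0\neq W\neq\g$, the elements $g$ for which $\Ad(g)W$ is $S$-invariant form a proper analytic subset of $G$, since the conjugates of $S$ generate $G$. Hence, for almost all $x$, the point $[W_t(x)]$ is defined for every $t<r(x)$. Fix $\mu_*\in\Prob(\PP V)$ and set
\[\mu(f)(x)=\frac{1}{1+r(x)}\Big(\mu_*(f)+\int_0^{r(x)}f([W_t(x)])\,dt\Big).\]
Inequality \eqref{almost} follows from the preceding paragraph.
\end{proof}

\subsection{Singular integrals}
Write $\g=\m\oplus\z$, where $\m=[\s,\g]$ and $\z$ is the centraliser of $\s$. This decomposition is $H$-invariant and $[\z,\m]\subset\m$. The frequencies in $\z^*$ are fixed by $S$, so Proposition \ref{prob} does not apply to ordinary principal symbols. We therefore give $\z$ weight two, in the manner of Rothschild and Stein \cite{RS}.

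Let $\delta_t$ act on $\m$ by $t$ and on $\z$ by $t^2$. The bracket $\delta_t^{-1}[\delta_tu,\delta_tv]$ is polynomial in $t$. Its value at $t=0$ is the $\z$-component of the bracket of the $\m$-components of $u$ and $v$. Let $N$ be the corresponding nilpotent group, with underlying set $\g$. Then $\z$ is central in $N$, and $H$ acts on $N$ by measure-preserving automorphisms commuting with the $\delta_t$.

\begin{notation}
Let $\cT=C_c^\infty(N)$ be the convolution $*$-algebra. Let $\cT_0$ be the ideal of functions with integral zero, and $\cT_1\subset\cT_0$ the ideal of functions with integral zero on each coset of $\z$. Let $\sigma$ be the automorphism $f\mapsto\det(\delta_2)\,f\circ\delta_2$. For $f\in\cT$ and $j\geq0$, put
\[\pi_j(f)=\int_\g f(u)\,\pi(\exp\delta_{2^{-j}}u)\,du\ \in\cI.\]
\end{notation}

The maps $\pi_j$ are $H$-equivariant and preserve adjoints, and $\pi_j\circ\sigma=\pi_{j+1}$. We sum them by means of the Cotlar--Stein lemma, as Knapp and Stein do for intertwining integrals \cite{KS}. That lemma states that $\|\sum T_j\|\leq\sum a_m$, with strong convergence, whenever $\|T_j^*T_k\|$ and $\|T_jT_k^*\|$ are at most $a_{j-k}^2$.

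\begin{lemma}\label{singular}
The series $T(f)=\sum_{j\geq0}\pi_j(f)$ converges strongly for $f\in\cT_0$. The map $T$ is continuous and $H$-equivariant, and $T(f)$ commutes with $C_0(X)$ modulo $\cK$.

Let $\omega$ be a state, vanishing on $\cI$, of a $C^*$-algebra containing $\cI$ and $T(\cT_0)$. Then $\lambda=\omega\circ T$ is non-zero and $\sigma$-invariant, and $\lambda(f^**f)\geq0$ for $f\in\cT_0$. For self-adjoint $F\in\cT_0$,
\begin{equation}\label{cotlar}
|\lambda(F)|\leq\sum_{m\in\Z}\|F*\sigma^mF\|_{C^*(N)}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For bounded $u,v$ and small $|t|$, the rescaled product $\delta_t^{-1}\log(\exp\delta_tu\,\exp\delta_tv)$ is analytic in $(t,u,v)$. At $t=0$ it is the product of $N$. Fix $f,f'\in\cT$. For large $j$ and bounded $w\in\g$, a change of variables gives
\begin{align}
\|\pi_j(f)\pi_j(f')-\pi_j(f*f')\|&\leq C2^{-j},\label{mult}\\
\|\pi_j(f)\big(\pi(\exp\delta_{2^{-j}}w)-1\big)\|&\leq C|w|.\label{lip}
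\end{align}
Suppose that $f'\in\cT_0$. Take $w=\delta_{2^{-m}}u$ in \eqref{lip} and integrate against $f'(u)$. This yields
\begin{equation}\label{orth}
\|\pi_j(f)\pi_{j+m}(f')\|\leq C2^{-m}\qquad(m\geq0).
\end{equation}
The series therefore converges by the Cotlar--Stein lemma, and $T$ is continuous by the Banach--Steinhaus theorem. For $a\in C_c^\infty(X)$, the commutator $[\pi_j(f),a]$ is compact and has norm $O(2^{-j})$. So $[T(f),a]$ is compact.

We have $T(f)-T(\sigma f)=\pi_0(f)\in\cI$. If $\varphi\in\cT$ has integral $1$, then $T(\sigma\varphi-\varphi)=1-\pi_0(\varphi)$. By \eqref{mult}, $T(f^**f)$ is congruent modulo $\cI$ to $\sum\pi_j(f)^*\pi_j(f)$. These three facts show that $\lambda$ is $\sigma$-invariant, non-zero and positive.

By \eqref{mult} again, $f\mapsto(\pi_j(f))_j$ is an $L^1$-contractive $*$-morphism modulo null sequences. Hence $\limsup_j\|\pi_j(f)\|\leq\|f\|_{C^*(N)}$. Now $|\lambda(F)|\leq\|\sum_{j\geq J}\pi_j(F)\|$ for every $J$. Apply the Cotlar--Stein lemma and let $J\to\infty$. Estimate \eqref{orth} justifies dominated convergence, and \eqref{cotlar} follows.
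\end{proof}

\subsection{An uncertainty principle}
For $\xi\in\z^*$, let $\|f\|_\xi$ be the supremum of $\|\tau(f)\|$ over the irreducible unitary representations $\tau$ of $N$ in which $\z$ acts by $e^{i\xi}$. Then $\|f\|_{C^*(N)}=\sup_\xi\|f\|_\xi$ and $\|\sigma f\|_\xi=\|f\|_{\xi/4}$.

The group $H$ acts on $\z^*$ through the compact group $H/S$, so we may give $\z^*$ an invariant norm. Let $f\in\cT_1$. Its Fourier transform along $\z$ is smooth, decays rapidly and vanishes at $\xi=0$. Hence, for all $h\in H$,
\begin{equation}\label{rho}
\|h\cdot f\|_\xi\leq\rho(\xi):=C_f\min(|\xi|,|\xi|^{-1}).
\end{equation}

\begin{lemma}\label{uncertainty}
If $f\in\cT_1$, then $\|f*(h\cdot f)^*\|_{C^*(N)}\to0$ as $h\to\infty$ in $H$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $h_n\to\infty$, irreducible representations $\tau_n$ with parameters $\xi_n$, and $c>0$ such that $|\langle\eta_n,\zeta_n\rangle|\geq c$. Here $\eta_n$ and $\zeta_n$ are images of unit vectors under $\tau_n(f^*)$ and $\tau_n(h_n\cdot f^*)$. By \eqref{rho} we may assume that $\xi_n\to\xi\neq0$. Since $f$ is smooth, for $u\in\m$ we have
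\begin{equation}\label{smooth}
\|\tau_n(u)\eta_n-\eta_n\|\leq C|u|,\qquad\|\tau_n(u)\zeta_n-\zeta_n\|\leq C|h_n^{-1}u|.
\end{equation}

Extend $\xi$ by zero on $\m$, and let $\g_\xi$ be its coadjoint stabiliser. The $S$-invariant form $\xi([u,v])$ on $\m$ has radical $\m\cap\g_\xi$. Let $\m'$ be an $S$-invariant complement of this radical. We claim that each simple ideal $\s_i$ of $\s$ acts non-trivially on $\m'$. Otherwise $[\s_i,\g]\subset\g_\xi$. The subalgebra generated by $[\s_i,\g]$ is normalised by the centraliser of $\s_i$, so it is a non-zero ideal of $\g$. As $\g$ is simple, we get $\g_\xi=\g$, contradicting $\xi\neq0$.

It follows that $S\to\mathrm{GL}(\m')$ is proper. Since $H=SK$, there are unit vectors $u_n\in\m'$ with $h_n^{-1}u_n\to0$. We may assume that $u_n\to u$. Choose $v\in\m$ with $\xi([u,v])=1$.

Let $\nu_n$ be the spectral measure of $\eta_n$ for the group $t\mapsto\tau_n(tu_n)$. Replacing $\eta_n$ by $\tau_n(av)\eta_n$ translates $\nu_n$ by $a\,\xi_n([u_n,v])$. By \eqref{smooth}, translation by $a$ changes $\nu_n$ by $O(|a|)$ in total variation, uniformly for large $n$. So the $\nu_n$ have densities of uniformly bounded variation, and these densities are uniformly bounded.

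Put $A_n=L^{-1}\int_0^L\tau_n(tu_n)\,dt$. Then $\|A_n\eta_n\|=O(L^{-1/2})$, uniformly for large $n$. For fixed $L$, \eqref{smooth} gives $A_n^*\zeta_n-\zeta_n\to0$. Hence $c=O(L^{-1/2})$, which is false for large $L$.
\end{proof}

\subsection{States at high frequency}

\begin{proposition}\label{high}
Let $\cS$ be a separable invariant $C^*$-algebra of $H$-continuous operators containing $1$, $\cI$ and $T(\cT_0)$. The space of states of $\cS$ that vanish on $\cI$ is negligible.
\end{proposition}

\begin{proof}
We distinguish states $\omega$ according to whether $\lambda=\omega\circ T$ vanishes on all the elements $f^**f$ with $f\in\cT_1$.

\emph{The open part.} Fix $f\in\cT_1$. We check that $\beta(\omega)=\lambda(f^**f)$ satisfies the hypothesis of Lemma \ref{cluster}. Given $h_1,\dots,h_k$, put $f_i=h_i\cdot f$ and $F=\sum f_i^**f_i$, so that $\sum\beta(h_i^{-1}\omega)=\lambda(F)$. Let
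\[\kappa=\max_{i\neq j}\|f_i*f_j^*\|_{C^*(N)}.\]
In every representation, $F$ has the same norm as the matrix $(f_i*f_j^*)$. By \eqref{rho},
\[\|F\|_\xi\leq R_\kappa(\xi):=\rho(\xi)^2+k\min(\kappa,\rho(\xi)^2).\]
Then \eqref{cotlar} gives
\[\lambda(F)\leq\sum_{m\in\Z}\sup_\xi\big(R_\kappa(\xi)R_\kappa(4^{-m}\xi)\big)^{1/2}.\]
We have $\rho(\xi)\rho(4^{-m}\xi)\leq C_f^24^{-|m|}$. For fixed $k$, dominated convergence shows that the right-hand side has a limit at most $C_f^2\sum_m4^{-|m|}$ as $\kappa\to0$. This bound does not depend on $k$. By Lemma \ref{uncertainty}, $\kappa$ is as small as we wish when the $h_i$ are sufficiently separated. So Lemma \ref{cluster} applies. Taking the union over $f\in\cT_1$, the open part is negligible.

\emph{The closed part.} Assume now that $\lambda(f^**f)=0$ for all $f\in\cT_1$. Fix $\varphi\in\cT$ of integral $1$. For $f\in\cT_0$, we have $f*\sigma^m\varphi\to f$ and $\sigma^mf*\varphi\to0$ in $\cT$. The $\sigma$-invariance of $\lambda$ thus gives
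\begin{equation}\label{limit}
\lambda(f)=\lim_{m\to\infty}\lambda\big(f*(\sigma^m\varphi-\sigma^{-m}\varphi)\big).
\end{equation}
By the Cauchy--Schwarz inequality, $\lambda$ vanishes on $\cT_1$. Through integration along $\z$, it descends to the test functions of integral zero on the abelian group $\m$. The structure theorem for conditionally positive definite distributions \cite[Ch.~II, \S4]{GV} gives, for such test functions,
\[\lambda(f^**f)=\int_{\m^*\setminus\{0\}}|\hat f|^2\,d\nu+b\big(d\hat f(0)\big).\]
Here $\nu$ is a uniquely determined positive Radon measure and $b$ is a non-negative Hermitian form.

Replacing $f$ by $\sigma^{-n}f$ leaves the left-hand side unchanged and multiplies the last term by $4^n$. So $b=0$. By uniqueness, $\nu$ is invariant under multiplication by $2$, and $\nu\neq0$ by \eqref{limit}. It descends to a finite non-zero measure $\bar\nu$ on the compact space $\Sigma=(\m^*\setminus\{0\})/2^\Z$, characterised by
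\[\lambda(f^**f)=\int_\Sigma\sum_{j\in\Z}|\hat f(2^j\theta)|^2\,d\bar\nu(\theta).\]
These integrands are continuous. When $f$ is the Laplacian of a function of integral $1$, the integrand is positive everywhere. The masses of the measures $\bar\nu$ are therefore bounded, and by uniqueness $\bar\nu$ depends continuously and equivariantly on $\omega$. Normalising $\bar\nu$ and projecting it maps the closed part to $\Prob(\PP\m^*)$. This space is negligible by Proposition \ref{prob}.
\end{proof}

\section{The ascent theorem}\label{ascent}

\begin{proof}[Proof of Theorem \ref{main}]
If $G$ satisfies BCC, so does $\Gamma$ by (P1). Suppose that $\Gamma$ satisfies BCC and that $G$ does not, and let $H$ be as in Section \ref{minimal}. We shall prove that $H$ satisfies BCC, which is a contradiction.

\emph{Step 1: $X$ is negligible.} Let $B$ be an $H$-algebra over $X$. Through the map $G\times_HX\to X$, the algebra $\Ind_H^GB$ is a $G$-algebra over $G/\Gamma$. It is therefore induced from $\Gamma$, and (P4) gives $\cO_H(B)=0$.

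\emph{Step 2: the algebra $\cD$.} Let $\cA_0$ consist of the $H$-continuous elements of $L^\infty(X)$ that vanish at infinity. It is an algebra over $X$. Let $\cA$ be generated by $\cA_0$ and the range of $\mu$. By \eqref{almost}, $\mu$ is equivariant modulo $\cA_0$, so the spectrum of $\cA/\cA_0$ maps equivariantly to $\Prob(\PP V)$. By Step 1 and Proposition \ref{prob}, $\cA$ is acyclic, and so is every equivariant quotient of $\cA/\cA_0$.

Put $\chi_n=\min(1,\max(0,2-r/n))$. These functions form an approximate unit of $C_0(X)$, and $\|h\cdot\chi_n-\chi_n\|\leq\ell(h)/n$. Let $\cP$ be the algebra of $H$-continuous operators on $L^2(X)$ that commute with $C_0(X)$ modulo $\cK$. Let
\[\cP_0=\{P\in\cP:\ \|\chi_nP\chi_n-P\|\to0\}.\]
This is an invariant ideal of $\cP$ containing $\cK$ and $\cA_0$, and $\cP_0/\cK$ is an algebra over $X$.

Put $\cB=\cP_0+\cA$. Then $\cB/\cK$ is an extension of a quotient of $\cA/\cA_0$ by $\cP_0/\cK$, so it is acyclic. Let $p$ be the projection onto the constants, $q=1-p$ and $\cD=q\cB q$. By Proposition \ref{corner}, $\C\to\cD$ is an equivalence.

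\emph{Step 3: the maps $\Phi_n$.} Recall that $C_0(X)\cdot\cI\subset\cK$. Kasparov's technical theorem \cite[Theorem 1.4]{Kasparov} provides an $H$-continuous operator $0\leq M\leq1$ such that
\[M\cdot C_0(X)\subset\cK,\qquad(1-M)\cdot\cI\subset\cK,\qquad h\cdot M-M\in\cK\quad(h\in H).\]
Let $\cS$ be the $C^*$-algebra generated by $\cK$, $\cI$, $M$, and the ranges of $\mu$ and $T$. It is separable, unital, invariant and contained in $\cP$. Define unital positive maps $\Phi_n:\cS\oplus C(\PP V)\to\cD$ by
\[\Phi_n(s,f)=q\big(\chi_ns\chi_n+(1-\chi_n^2)\mu(f)\big)q.\]
Since $r\geq n$ on the support of $1-\chi_n^2$, inequality \eqref{almost} shows that these maps are asymptotically equivariant, uniformly on compact sets. Also $\Phi_n(p,0)\to0$.

By Proposition \ref{mean}, it suffices to show that the states of $\cS\oplus C(\PP V)$ vanishing on $(p,0)$ form a negligible space. Those that are non-zero on $C(\PP V)$ form an open set that maps to $\Prob(\PP V)$. We are left with the states $\omega$ of $\cS$ such that $\omega(p)=0$.

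\emph{Step 4: the states of $\cS$.} We divide them into three invariant pieces, each open in what remains.

First consider the states that are non-zero on $\cK$. Such a state satisfies $\omega(e)>0$ for the projection $e$ onto some unit vector $\eta$ orthogonal to the constants. Comparison with the Gram matrix gives
\[\Big\|\sum_{i=1}^kh_i\cdot e\Big\|\leq1+k\max_{i\neq j}|\langle\pi(h_i^{-1}h_j)\eta,\eta\rangle|.\]
By the Howe--Moore theorem \cite{HM}, the coefficient of $\eta$ vanishes at infinity. So Lemma \ref{cluster} applies to $\beta(\omega)=\omega(e)$ with $C=2$, and this piece is negligible.

Next consider the states that vanish on $\cK$ and have $\omega(M^2)>0$. Since $M\cA_0\subset\cK$, the map $f\mapsto M\mu(f)M$ is equivariant modulo $\cK$. The formula
\[f\longmapsto\omega(M\mu(f)M)/\omega(M^2)\]
maps this piece continuously and equivariantly to $\Prob(\PP V)$. So it is negligible.

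The remaining states vanish on $\cK$ and on $M^2$. Write $a=Ma+(1-M)a$ for $a\in\cI$. The Cauchy--Schwarz inequality shows that these states vanish on $\cI$. They form a negligible space by Proposition \ref{high}. Hence $H$ satisfies BCC.
\end{proof}

\section{Consequences}\label{consequences}

\begin{corollary}\label{lattices}
Let $G$ be a connected simple Lie group with finite centre. If one lattice of $G$ satisfies BCC, then so does every closed subgroup of every connected Lie group locally isomorphic to $G$. In particular, either all lattices of $G$ satisfy BCC or none does.
\end{corollary}

\begin{proof}
The adjoint group satisfies BCC by Theorem \ref{main} and (P5). Its coverings do by (P2), and their closed subgroups by (P1).
\end{proof}

Thus extending the theorem of \cite{MTY} to arbitrary coefficients, for a single uniform lattice in $\SL_n(\R)$, would prove the conjecture for $\SL_n(\Z)$ and for every other discrete subgroup. Conversely, if the conjecture with coefficients fails for some closed subgroup of $G$, it fails for the fundamental group of a closed locally symmetric manifold.

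\begin{corollary}
For infinitely many $n\geq2$, choose a lattice $\Gamma_n$ in $\SL_n(\R)$, for instance $\SL_n(\Z)$ or a subgroup of finite index in it. The groups $\Gamma_n$ all satisfy BCC if and only if every almost connected locally compact group does.
\end{corollary}

\begin{proof}
The quotient of an almost connected group by its amenable radical is an open subgroup of the automorphism group of a semisimple Lie algebra. It embeds as a closed subgroup of $\SL_n(\R)$ for all large $n$. One implication therefore follows from Corollary \ref{lattices} and (P2), and the other from (P1).
\end{proof}

\begin{remark}
In real rank one, uniform lattices are hyperbolic. Theorem \ref{main} and \cite{Laf12} then give another proof of the conjecture with coefficients for $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$, independent of the programme of \cite{Julg,GG}. In higher rank, Theorem \ref{main} shows that the conjectures for $G$ and for its lattices are the same problem, but it does not solve that problem.
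\end{remark}

\begin{remark}
The simplicity of $G$ is essential in Lemma \ref{uncertainty}. If $S$ lies in one factor of a product, the frequencies along the other factors give rise to no uncertainty principle. The argument therefore leaves open the case of general irreducible lattices in products.
\end{remark}

\end{document}
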